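# Hall polynomials exist for all representation-finite algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Ringel's conjecture that every representation-finite algebra over a finite field has Hall polynomials. The polynomials are given by an explicit recursion and depend only on the Auslander–Reiten quiver. The same recursion counts extensions with a given middle term in locally finite exact and triangulated categories. As an application, every Frobenius category of finite type over a finite field has a generic semi-derived Hall algebra, which embeds in a quantum torus.

## 1. Introduction

Let $A$ be a finite-dimensional algebra over a finite field $k$. For finite-dimensional modules $M,N,L$, the *Hall number* $F^L_{MN}$ counts the submodules of $L$ that are isomorphic to $N$ and have quotient isomorphic to $M$. For a finite extension $K/k$, write $M^K=M\otimes_kK$. The extension is *conservative* if $(\operatorname{End}x/\operatorname{rad}\operatorname{End}x)\otimes_kK$ is a field for every indecomposable module $x$.

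**Conjecture** (Ringel [R1, R2]). If $A$ is representation-finite, then for all $M,N,L$ there is $\varphi^L_{MN}\in\mathbb Z[T]$ such that
$$\varphi^L_{MN}(|K|)=F^{L^K}_{M^KN^K}$$
for every conservative extension $K/k$.

### Previous results

The classical case is that of modules over a discrete valuation ring [Ha]. Hall polynomials were subsequently constructed for:

- representation-directed algebras (Ringel [R1]);
- cyclic serial algebras (Guo [Gu]) and Nakayama algebras (see Nasr-Isfahani [NI]);
- representation-finite trivial extension algebras (Peng [Pe]);
- representation-finite cluster-tilted and repetitive cluster-tilted algebras (Fu [Fu]);
- the gentle algebras $\Lambda(n-1,1,1)$ (Chen–Yang [CY]).

The last paper, from 2024, records the general problem as open.

For exact categories, the known cases include prinjective modules over posets of finite prinjective type [Ko], periodic complexes of projectives over Dynkin quivers [CD, RSZ], Nakajima categories satisfying an Ext-vanishing condition [SS], and certain categories of invariant subspaces [KK].

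### New results

Call an essentially small exact category *finitary over $k$* if it is $k$-linear and idempotent complete, with finite-dimensional $\operatorname{Hom}$ and $\operatorname{Ext}^1$ spaces. It has *finite type* if it has finitely many indecomposables up to isomorphism.

**Theorem A.** *Ringel's conjecture is true. The polynomials $\varphi^L_{MN}$ depend only on the valued Auslander–Reiten quiver of $A$, with each vertex labelled by the degree of its residue field over $k$. More generally, Hall polynomials exist for every finitary exact category of finite type over $k$.*

There is no assumption on the characteristic, and the algebra need not be split or standard.

We deduce Theorem A from **Theorem B** (Section 2), a universal formula for numbers of extensions. It needs no ground field and also applies to triangulated categories. **Theorem C** (Section 6) constructs generic Hall algebras and generic semi-derived Hall algebras inside a quantum torus.

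### Method and credit

Our method has a parallel in Gorsky's work [Go] on semi-derived Hall algebras, which generalizes Bridgeland's construction [Br]. He separates the Hall product of a Frobenius category into two parts. Extensions are counted in the stable category, while projective summands contribute only a class in a split Grothendieck group and an Euler form factor.

We make a similar separation without assuming that the category is Frobenius. We count among modules over the stable category, and then recover the middle term, including its projective summands, in the split Grothendieck group. An Euler characteristic identity (Lemma 3.4) turns the count into a closed recursion.

Studying maps to $M$ through subfunctors of $\operatorname{Hom}(-,M)$ is due to Auslander [A1]; see also [R3]. Lemma 2.1 is standard Auslander–Reiten theory (cf. [INP]), and Lemma 3.3 is a form of the Butler–Auslander theorem [Bu, A2]. We include proofs of both. Lemma 3.4 is analogous to the rank computation for the tautological complex on a quiver variety [Na]. The main new step is the double count (4.1).

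## 2. The universal polynomials

### Setting

Let $\mathcal C$ be an essentially small Krull–Schmidt extriangulated category [NP], with extension bifunctor $\mathbb E$. For Ringel's conjecture, the reader may take $\mathcal C=\operatorname{mod}A$ and $\mathbb E=\operatorname{Ext}^1$, and read "conflation" as "short exact sequence". In a triangulated category, $\mathbb E(M,N)=\mathcal C(M,N[1])$.

Write $P_M=\mathcal C(-,M)$. We use three standard facts. For exact categories they are familiar properties of $\operatorname{Ext}^1$ and pullbacks. In general they are Corollary 3.12, axiom (ET4)$^{\rm op}$ and Proposition 3.15 of [NP].

**(E1)** A conflation $N\to L\to M$ of class $\xi$ gives exact sequences
$$P_N\to P_L\to P_M\to\mathbb E(-,N)\to\mathbb E(-,L)\to\mathbb E(-,M),$$
$$\mathcal C(M,-)\to\mathcal C(L,-)\to\mathcal C(N,-)\to\mathbb E(M,-)\to\mathbb E(L,-)\to\mathbb E(N,-).$$
The connecting maps are $f\mapsto f^*\xi$ and $g\mapsto g_*\xi$.

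**(E2)** Let $Y'\xrightarrow{i'}X'\xrightarrow{p'}M$ and $Z\to X\xrightarrow{r}X'$ be conflations, the second of class $\eta$. Then there are a conflation $Y\to X\xrightarrow{p'r}M$ and a conflation $Z\to Y\to Y'$ of class $i'^*\eta$.

**(E3)** Let $N_j\to L_j\xrightarrow{p_j}M$ be conflations of classes $\xi_j$, for $j=1,2$. Then there are an object $W$ and conflations $N_1\to W\to L_2$ and $N_2\to W\to L_1$ of classes $p_2^*\xi_1$ and $p_1^*\xi_2$.

If $P_{L_1}$ and $P_{L_2}$ have the same image in $P_M$, both classes in (E3) vanish by (E1). In that case
$$N_1\oplus L_2\cong N_2\oplus L_1.\tag{2.1}$$

Let $I$ be a set of representatives of the indecomposables. **We assume that each $k_x=\operatorname{End}x/\operatorname{rad}\operatorname{End}x$ is finite**, and put $q_x=|k_x|$. The split Grothendieck group is the free abelian group $\mathbb Z^{(I)}$. The class of $M$ is $[M]=\sum_x[M]_x\,x$. Throughout, $m=[M]$, $n=[N]$ and $l=[L]$.

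For $x,y\in I$, a nonzero $\delta\in\mathbb E(x,y)$ is *almost split* if $f^*\delta=0$ and $g_*\delta=0$ for all radical morphisms $f$ ending at $x$ and $g$ starting at $y$. If $y\to Z\to x$ realizes $\delta$, then by (E1) this means
$$\operatorname{im}(P_Z\to P_x)=\operatorname{rad}(-,x),\qquad \operatorname{im}\big(\mathcal C(Z,-)\to\mathcal C(y,-)\big)=\operatorname{rad}(y,-).\tag{2.2}$$
Let $J\subseteq I$ be the set of $x$ for which such a $\delta$ exists. For $x\in J$, fix an almost split conflation
$$\tau x\to\theta x\to x$$
and call its class $\delta_x$.

**Lemma 2.1.**

(a) *The objects $\tau x$ and $\theta x$ are determined by $x$ up to isomorphism. The map $\tau:J\to I$ is injective, and $q_{\tau x}=q_x$.*

(b) *If $x\in I$ and $\mathbb E(x,-)$ is a nonzero functor of finite length, then $x\in J$.*

*Proof.* (a) Let $\delta\in\mathbb E(x,y)$ and $\delta'\in\mathbb E(x',y)$ be almost split. The first map $i$ of a conflation realizing $\delta$ is radical, so $i_*\delta'=0$. By (E1), $\delta'=h^*\delta$ for some $h:x'\to x$. Since $\delta'\ne0$, the map $h$ is not radical, so it is an isomorphism. Dually, almost split classes in $\mathbb E(x,y)$ and $\mathbb E(x,y')$ differ by an isomorphism $y\to y'$. Thus each end term determines the other. The middle term is then determined by (2.1).

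Applying this to the classes $g_*\delta$ and $h^*\delta$, for automorphisms $g$ and $h$, gives
$$\{g_*\delta:g\in\operatorname{Aut}y\}=\{h^*\delta:h\in\operatorname{Aut}x\}.$$
These sets have $q_y-1$ and $q_x-1$ elements respectively.

(b) A simple subfunctor of $\mathbb E(x,-)$ provides $y\in I$ and $0\ne\delta\in\mathbb E(x,y)$ killed by all radical maps starting at $y$. Suppose that $f:Z\to x$ satisfies $f^*\delta\ne0$. Realize $f^*\delta$ by $y\xrightarrow{j}W\to Z$. Then $j$ is not a split monomorphism, so it is radical and $j_*\delta=0$. By (E1), $\delta=h^*f^*\delta$ for some $h:x\to Z$. Hence $1-fh$ is not invertible, and $f$ is not radical. So $\delta$ is almost split. ∎

Extend $\tau$ linearly, and define a linear map
$$\partial:\mathbb Z^{(J)}\to\mathbb Z^{(I)},\qquad \partial x=x+\tau x-[\theta x].$$

From now on, a functor is an additive contravariant functor from $\mathcal C$ to abelian groups. The functor $S_x=P_x/\operatorname{rad}(-,x)$ is simple, with endomorphism ring $k_x$.

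Let $\mathcal D$ be the category of finite length functors whose composition factors are among the $S_x$ with $x\in J$. These functors vanish on projective objects, so they are modules over the stable category. For $Q\in\mathcal D$, the *class* $[Q]\in\mathbb N^{(J)}$ is its vector of composition multiplicities. For $\beta\in\mathbb N^{(J)}$, put $S^\beta=\bigoplus_xS_x^{\beta_x}$.

By Yoneda's lemma, $\xi\in\mathbb E(M,N)$ is the same as a morphism $P_M\to\mathbb E(-,N)$. Its image $D_\xi$ is the *defect* of $\xi$.

### The recursion

Take variables $T_x$ for $x\in J$, and order vectors componentwise. For integers $a$ and $b\geq0$, let ${a\brack b}_T$ be the Gaussian polynomial, with the conventions ${a\brack 0}_T=1$ for all $a$, and ${a\brack b}_T=0$ if $b>0$ and $a<b$. For $t\in\mathbb Z^{(I)}$ and $\beta\in\mathbb N^{(J)}$, put
$${t\brack\beta}=\prod_{x\in J}{t_x\brack\beta_x}_{T_x},\qquad \mu(\beta)=\prod_{x\in J}(-1)^{\beta_x}T_x^{\beta_x(\beta_x-1)/2}.$$

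For $m\in\mathbb Z^{(I)}$ and $s\le v$ in $\mathbb N^{(J)}$, define $G_m(v,s)$ by induction on $\sum_xv_x$. Set $G_m(0,0)=1$, and $G_m(v,0)=0$ for $v\neq0$. For $s\ne0$, set
$$G_m(v,s)=\sum_{s\le\beta\le v}\mu(\beta-s){\beta\brack s}\sum_{0\le s'\le v-\beta}{m-\partial(v-\beta)+\tau s'\brack\beta}\,G_m(v-\beta,s').\tag{2.3}$$
Finally, for $n\in\mathbb N^{(I)}$, put
$$\varepsilon^v_{m,n}=\sum_{0\le s\le v}G_m(v,s)\prod_{x\in J}\Big(T_x^{(v_x-s_x)n_{\tau x}}\prod_{i=0}^{s_x-1}\big(T_x^{n_{\tau x}}-T_x^i\big)\Big).\tag{2.4}$$
These are polynomials with integer coefficients. They involve $T_x$, $\tau x$ and $[\theta x]$ only for $x$ in the support of $v$.

Call $\mathcal C$ *locally finite* if $\mathbb E(-,M)$ and $\mathbb E(M,-)$ have finite length for all $M$. This holds whenever $I$ and all the groups $\mathbb E(M,N)$ are finite. Let $\mathbb E(M,N)_L$ be the set of classes with middle term isomorphic to $L$.

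**Theorem B.** *For all $M,N\in\mathcal C$ and $v\in\mathbb N^{(J)}$,*
$$\#\{\xi\in\mathbb E(M,N):D_\xi\in\mathcal D,\ [D_\xi]=v\}=\varepsilon^v_{m,n}\big|_{T_x=q_x}.$$
*The middle term of each such $\xi$ has class $m+n-\partial v$. If $\mathcal C$ is locally finite, then every defect lies in $\mathcal D$, and hence*
$$|\mathbb E(M,N)_L|=\sum_{v:\ \partial v=m+n-l}\varepsilon^v_{m,n}\big|_{T_x=q_x},$$
*with only finitely many nonzero terms.*

In a locally finite triangulated category, such as a cluster category of Dynkin type over a finite field, this counts the morphisms with a prescribed cone.

## 3. Cofinite subfunctors

Call $U\subseteq P_M$ *cofinite* if $P_M/U\in\mathcal D$. Write $\overline{\mathcal C}=\mathcal C/\operatorname{rad}$. For $y\in I$, the space $\overline{\mathcal C}(y,N)$ has dimension $n_y$ over $k_y$.

**Lemma 3.1.** *For $x\in J$ there is an isomorphism, natural in $N$,*
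$$\operatorname{Hom}(S_x,\mathbb E(-,N))\cong\overline{\mathcal C}(\tau x,N).$$
*In particular, this group has $q_x^{n_{\tau x}}$ elements.*

*Proof.* Since $S_x=\operatorname{coker}(P_{\theta x}\to P_x)$, the left side is the kernel of $\mathbb E(x,N)\to\mathbb E(\theta x,N)$. By (E1), this is naturally isomorphic to the cokernel of $\mathcal C(\theta x,N)\to\mathcal C(\tau x,N)$. Now use (2.2) and $q_{\tau x}=q_x$. ∎

**Lemma 3.2.** *Let $U\subseteq P_M$ be cofinite. Put $Q=P_M/U$ and $v=[Q]$.*

(a) *There is a conflation $Y\xrightarrow{i}X\xrightarrow{p}M$ such that $U$ is the image of $P_X\to P_M$, and*
$$[Y]=\tau v,\qquad [X]-[Y]=m-\partial v.$$

(b) *For every $N$, we have $|\operatorname{Hom}(Q,\mathbb E(-,N))|=\prod_{x\in J}q_x^{v_xn_{\tau x}}$.*

*Proof.* We induct on the length of $Q$. If $Q=0$, take $0\to M\to M$. Otherwise choose $U\subset U'\subseteq P_M$ with $U'/U\cong S_x$ for some $x\in J$. Let $Y'\xrightarrow{i'}X'\xrightarrow{p'}M$ be a conflation as in (a) for $U'$.

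(a) The epimorphism $\pi:P_{X'}\to U'\to S_x$ is represented by a non-radical map $u:X'\to x$. Such a map is a split epimorphism, so we may write $X'=x\oplus X''$ with $u$ the projection. Then $\ker\pi=\operatorname{rad}(-,x)\oplus P_{X''}$.

Put $X=\theta x\oplus X''$. Adding $X''$ to the almost split conflation gives a conflation
$$\tau x\to X\xrightarrow{r}X'$$
of class $u^*\delta_x$. The image of $P_X\to P_{X'}$ is $\ker\pi$. So $p=p'r$ induces a map $P_X\to P_M$ with image $U$.

By (E2), there are conflations $Y\to X\xrightarrow{p}M$ and $\tau x\to Y\to Y'$, the second of class $(ui')^*\delta_x$. Since $p'i'=0$, we have $i'\in(\ker\pi)(Y')$. Thus $ui'$ is radical, and the second conflation splits. Therefore
$$[Y]=[Y']+\tau x,\qquad [X]=[X']-x+[\theta x],$$
which proves (a).

(b) We have $\operatorname{Hom}(Q,\mathbb E(-,N))=\ker p^*$, where $p^*$ is the composite
$$\mathbb E(M,N)\xrightarrow{p'^*}\mathbb E(X',N)\xrightarrow{r^*}\mathbb E(X,N).$$
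Since $i'\in(\ker\pi)(Y')$, the map $i'$ factors through $r$. Hence $\ker r^*\subseteq\ker i'^*=\operatorname{im}p'^*$, by (E1). It follows that
$$|\ker p^*|=|\ker p'^*|\cdot|\ker r^*|.$$
Finally, $\ker r^*\cong\ker(\mathbb E(x,N)\to\mathbb E(\theta x,N))$ has $q_x^{n_{\tau x}}$ elements by Lemma 3.1. This completes the induction. ∎

**Lemma 3.3.** *If $N\to L\to M$ has class $\xi$ and $D_\xi\in\mathcal D$, then $l=m+n-\partial[D_\xi]$.*

*Proof.* Let $U$ be the image of $P_L\to P_M$. Then $P_M/U\cong D_\xi$. Take a conflation $Y\to X\to M$ for $U$ as in Lemma 3.2. By (2.1), $N\oplus X\cong Y\oplus L$. So $l=n+[X]-[Y]=m+n-\partial[D_\xi]$. ∎

The next lemma says that the class and the socle of $P_M/U$ determine the top of $U$.

**Lemma 3.4.** *Let $U\subseteq P_M$ be cofinite, with $[P_M/U]=v$ and $\operatorname{soc}(P_M/U)\cong S^s$. Then $U$ has a largest semisimple quotient. It is isomorphic to $\bigoplus_{y\in I}S_y^{t_y}$, where*
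$$t=m-\partial v+\tau s.$$

*Proof.* Take $Y\xrightarrow{i}X\to M$ as in Lemma 3.2. By (E1),
$$U\cong\operatorname{coker}(P_Y\to P_X),\qquad P_M/U\cong\ker\big(\mathbb E(-,Y)\to\mathbb E(-,X)\big).\tag{3.1}$$
The functor $\overline{\mathcal C}(-,X)$ is semisimple, and every morphism from $P_X$ to a semisimple functor factors through it. So the largest semisimple quotient of $U$ is the cokernel of $\overline{\mathcal C}(-,Y)\to\overline{\mathcal C}(-,X)$.

For $y\in I$, let $i_y:\overline{\mathcal C}(y,Y)\to\overline{\mathcal C}(y,X)$ be the $k_y$-linear map induced by $i$. Then
$$t_y=\dim\operatorname{coker}i_y=[X]_y-[Y]_y+\dim\ker i_y=(m-\partial v)_y+\dim\ker i_y.$$

If $y\notin\tau J$, then $[Y]_y=(\tau v)_y=0$, so $\ker i_y=0$.

If $y=\tau x$, apply $\operatorname{Hom}(S_x,-)$ to the second isomorphism in (3.1). By the naturality in Lemma 3.1,
$$\ker i_y\cong\operatorname{Hom}(S_x,P_M/U).$$
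This group has $q_x^{s_x}=q_y^{s_x}$ elements, so $\dim\ker i_y=s_x$.

Since $\tau$ is injective, in both cases $\dim\ker i_y=(\tau s)_y$. ∎

## 4. Proof of Theorem B

In this section all polynomials are evaluated at $T_x=q_x$. Let $g_M(v,s)$ be the number of cofinite $U\subseteq P_M$ with $[P_M/U]=v$ and $\operatorname{soc}(P_M/U)\cong S^s$.

**Proposition 4.1.** *The number $g_M(v,s)$ is finite and equals $G_m(v,s)$.*

*Proof.* We induct on $\sum_xv_x$. The case $v=0$ is clear, so let $v\ne0$. A nonzero functor of finite length has a nonzero socle, so $g_M(v,0)=0$.

Fix $0\ne\beta\le v$. We count in two ways the pairs of cofinite subfunctors
$$U\subset U'\subseteq P_M\quad\text{with}\quad[P_M/U]=v,\quad U'/U\cong S^\beta.$$

First choose $U$. If $\operatorname{soc}(P_M/U)\cong S^r$, then $U'/U$ is any subfunctor of this socle isomorphic to $S^\beta$. There are ${r\brack\beta}$ choices.

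Alternatively, first choose $U'$, with $[P_M/U']=v-\beta$. Suppose that $\operatorname{soc}(P_M/U')\cong S^{s'}$. Choosing $U$ amounts to choosing a subfunctor of the largest semisimple quotient of $U'$ whose quotient is isomorphic to $S^\beta$. Every $U$ obtained in this way is cofinite. By Lemma 3.4 there are ${m-\partial(v-\beta)+\tau s'\brack\beta}$ choices.

Therefore
$$\sum_{0\le r\le v}{r\brack\beta}g_M(v,r)=\sum_{0\le s'\le v-\beta}{m-\partial(v-\beta)+\tau s'\brack\beta}g_M(v-\beta,s').\tag{4.1}$$
The right side is finite by induction. Taking $\beta=r$ shows that each $g_M(v,r)$ with $r\neq0$ is finite.

The identities ${r\brack\beta}{\beta\brack s}={r\brack s}{r-s\brack\beta-s}$ and $\sum_{j=0}^a(-1)^jT^{j(j-1)/2}{a\brack j}_T=\delta_{a,0}$ give
$$\sum_{s\le\beta\le v}\mu(\beta-s){\beta\brack s}{r\brack\beta}=\delta_{r,s}\qquad(0\le r,s\le v).$$
Fix $s\ne0$, so that (4.1) holds for all $\beta$ with $s\le\beta\le v$. Multiply (4.1) by $\mu(\beta-s){\beta\brack s}$ and sum over these $\beta$. The left side becomes $g_M(v,s)$. By induction, the right side becomes the right side of (2.3). ∎

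**Lemma 4.2.** *Let $Q=P_M/U\in\mathcal D$ have class $v$ and socle $S^s$. The number of monomorphisms $Q\to\mathbb E(-,N)$ is*
$$\prod_{x\in J}\Big(q_x^{(v_x-s_x)n_{\tau x}}\prod_{i=0}^{s_x-1}\big(q_x^{n_{\tau x}}-q_x^i\big)\Big).$$

*Proof.* Put $H=\mathbb E(-,N)$, and consider the exact sequence
$$0\to\operatorname{Hom}(Q/\operatorname{soc}Q,H)\to\operatorname{Hom}(Q,H)\to\operatorname{Hom}(\operatorname{soc}Q,H).$$
Both $Q$ and $Q/\operatorname{soc}Q$ are quotients of $P_M$. By Lemmas 3.2(b) and 3.1, the three groups have orders
$$\prod_xq_x^{(v_x-s_x)n_{\tau x}},\qquad\prod_xq_x^{v_xn_{\tau x}},\qquad\prod_xq_x^{s_xn_{\tau x}}.$$
Hence the last map is surjective, and its fibres have $\prod_xq_x^{(v_x-s_x)n_{\tau x}}$ elements.

A morphism $Q\to H$ is injective exactly when its restriction to the socle is injective. A monomorphism $S^s\to H$ is a choice, for each $x$, of an ordered $s_x$-tuple of linearly independent vectors in the $k_x$-space $\operatorname{Hom}(S_x,H)$. This space has dimension $n_{\tau x}$, and the formula follows. ∎

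*Proof of Theorem B.* A class $\xi\in\mathbb E(M,N)=\operatorname{Hom}(P_M,\mathbb E(-,N))$ is the same as a subfunctor $U\subseteq P_M$, its kernel, together with a monomorphism $P_M/U\to\mathbb E(-,N)$. Under this correspondence $D_\xi\cong P_M/U$. Sort the subfunctors $U$ by the socle of $P_M/U$. Proposition 4.1 and Lemma 4.2 then give exactly (2.4). The statement about the middle term is Lemma 3.3.

Suppose that $\mathcal C$ is locally finite. If $S_x$ is a composition factor of $\mathbb E(-,N)$, then $\mathbb E(x,N)\ne0$, so $x\in J$ by Lemma 2.1(b). Thus $\mathbb E(-,N)\in\mathcal D$. Its subfunctors $D_\xi$ also lie in $\mathcal D$, and their classes are bounded by $[\mathbb E(-,N)]$. ∎

**Example.** For the three-subspace quiver of type $D_4$, let $p_0$ be the simple projective and $p_1,p_2,p_3$ the other indecomposable projectives. There are almost split sequences
$$p_0\to\textstyle\bigoplus_ip_i\to y,\qquad p_i\to y\to w_i,\qquad y\to\bigoplus_iw_i\to z\qquad(i=1,2,3).$$
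Take $M=z$, $N=p_0$ and $v=z+w_1+w_2+w_3+y$. Then $m+n-\partial v=y$.

The right side of (4.1) is nonzero only for $\beta=w_i+y$, $\beta=w_i$ and $\beta=y$. In each case there is a single $U'$, with top $w_i+y$, $w_i+p_i$ and $2y$ respectively. Hence
$$g_M(v,w_i+y)=1,\qquad g_M(v,w_i)=0,\qquad g_M(v,y)=(q+1)-3.$$
Only $s=y$ contributes to (2.4), so $|\operatorname{Ext}^1(z,p_0)_y|=(q-2)(q-1)$. This recovers the known Hall polynomial $T-2$.

## 5. Proof of Ringel's conjecture

In an exact category with finite morphism sets, let $F^L_{MN}$ count the admissible subobjects of $L$ isomorphic to $N$ with quotient isomorphic to $M$. Riedtmann's formula [Rie] states that
$$F^L_{MN}=\frac{|\operatorname{Ext}^1(M,N)_L|\;|\operatorname{Aut}L|}{|\operatorname{Hom}(M,N)|\;|\operatorname{Aut}M|\;|\operatorname{Aut}N|}.\tag{5.1}$$
Indeed, $\operatorname{Aut}M\times\operatorname{Aut}N$ acts freely on the set of conflations $N\to L\to M$, with $F^L_{MN}$ orbits. The group $\operatorname{Aut}L$ acts on the same set with orbit set $\operatorname{Ext}^1(M,N)_L$ and stabilizers isomorphic to $\operatorname{Hom}(M,N)$.

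In the Krull–Schmidt case, reducing $\operatorname{End}M$ modulo its radical gives
$$|\operatorname{Aut}M|=|\operatorname{End}M|\prod_{x\in I}\prod_{i=1}^{m_x}(1-q_x^{-i}).\tag{5.2}$$

Now let $\mathcal C$ be a finitary exact category over $k$. It is Krull–Schmidt. Put $d_x=[k_x:k]$ and $\langle m,n\rangle=\dim_k\mathcal C(M,N)$, extended bilinearly to $\mathbb Z^{(I)}$. Left exactness of $\operatorname{Hom}$ and (2.2) give
$$\langle m,\partial v\rangle=\sum_{x\in J}d_xm_xv_x,\qquad\langle\partial v,n\rangle=\sum_{x\in J}d_xv_xn_{\tau x}.\tag{5.3}$$
Write $G_m(v,s)(T)$ and $\varepsilon^v_{m,n}(T)$ for the polynomials obtained by substituting $T_x=T^{d_x}$.

### Extension of scalars

For a finite extension $K/k$, let $\mathcal C^K$ be the category of objects $X$ of $\mathcal C$ equipped with a $k$-algebra homomorphism $K\to\operatorname{End}X$. Morphisms commute with $K$. Conflations are the sequences that are conflations in $\mathcal C$. This is an idempotent complete exact category, and $(\operatorname{mod}A)^K=\operatorname{mod}(A\otimes_kK)$.

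The functor $X\mapsto X^K=X\otimes_kK$ is exact and left adjoint to the exact forgetful functor. Consequently
$$\mathcal C^K(X^K,Y^K)=\mathcal C(X,Y)\otimes_kK,\qquad\operatorname{Ext}^1_{\mathcal C^K}(X^K,Z)\cong\operatorname{Ext}^1_{\mathcal C}(X,Z).\tag{5.4}$$
Since $K/k$ is separable, the multiplication $K\otimes_kK\to K$ splits as a map of bimodules. Hence every object of $\mathcal C^K$ is a summand of some $X^K$. In particular, $\mathcal C^K$ is finitary over $K$.

Call $K$ *conservative for $x$* if $k_x\otimes_kK$ is a field, that is, if $[K:k]$ is prime to $d_x$.

**Lemma 5.1.**

(a) *The objects $x^K$, for those $x\in I$ for which $K$ is conservative, are indecomposable and pairwise non-isomorphic. The residue field of $x^K$ has $|K|^{d_x}$ elements.*

(b) *If $x\in J$ and $K$ is conservative for $x$, then $(\tau x)^K\to(\theta x)^K\to x^K$ is almost split.*

(c) *If $\mathcal C$ has finite type and $K$ is conservative for all $x$, then $x\mapsto x^K$ identifies the data $I,J,\tau,\partial,(d_x),\langle\,,\rangle$ of $\mathcal C$ over $k$ with those of $\mathcal C^K$ over $K$.*

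*Proof.* The ideal $(\operatorname{rad}\operatorname{End}X)\otimes_kK$ of $\operatorname{End}(X^K)$ is nilpotent. By separability the quotient is semisimple, so this ideal is the radical. Applying this to $X\oplus Y$ gives
$$\operatorname{rad}(X^K,Y^K)=\operatorname{rad}(X,Y)\otimes_kK.$$
This proves (a).

In (b), both end terms are indecomposable, since $d_{\tau x}=d_x$. Tensoring with $K$ shows that (2.2) holds on all objects $X^K$. It therefore holds on their summands, that is, on all objects.

In (c), every indecomposable is a summand of some $X^K$, so it is isomorphic to some $x^K$. If $x\notin J$, then $x$ is projective by Lemma 2.1(b), and $x^K$ is projective by (5.4). The rest follows from (a), (b) and (5.4). ∎

The next result does not require finite type.

**Proposition 5.2.** *Let $\mathcal C$ be a finitary exact category over $k$. Suppose that $m+n-l=\partial v$ with $v\in\mathbb N^{(J)}$. Let $\Sigma$ be the finite set of indecomposable summands of $M,N,L$ and of the objects $x,\tau x,\theta x$ with $v_x\neq0$. Put*
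$$a_m(T)=T^{\langle m,m\rangle}\prod_{x\in I}\prod_{i=1}^{m_x}(1-T^{-id_x}),\qquad\varphi^L_{MN}(T)=\frac{\varepsilon^v_{m,n}(T)\,a_l(T)}{T^{\langle m,n\rangle}\,a_m(T)\,a_n(T)}.\tag{5.5}$$
*Then $\varphi^L_{MN}\in\mathbb Z[T]$, and $\varphi^L_{MN}(|K|)=F^{L^K}_{M^KN^K}$ whenever $K$ is conservative for all $x\in\Sigma$.*

*Proof.* Let $\xi\in\operatorname{Ext}^1(M,N)_L$. The exact sequence $0\to P_N\to P_L\to P_M\to D_\xi\to0$ and (5.3) give
$$\dim_kD_\xi(y)=\langle y,\partial v\rangle=d_yv_y\qquad(y\in I),$$
where $v_y=0$ for $y\notin J$. So $D_\xi$ has finite length, lies in $\mathcal D$, and has class $v$. Conversely, every $\xi$ with such a defect has middle term $L$, by Lemma 3.3. Theorem B now gives
$$|\operatorname{Ext}^1(M,N)_L|=\varepsilon^v_{m,n}(|k|).$$

By Lemma 5.1(a) and (b), the same argument applies in $\mathcal C^K$, with the same polynomial $\varepsilon^v_{m,n}(T)$. Together with (5.1), (5.2) and (5.4), it gives $\varphi^L_{MN}(|K|)=F^{L^K}_{M^KN^K}$.

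It remains to prove integrality, for which we use Ringel's argument [R1]. Since $\langle m,m\rangle\ge\sum_xd_xm_x^2$, each $a_m$ is a monic polynomial in $\mathbb Z[T]$. So the denominator $D$ in (5.5) is monic. Division with remainder gives $\varphi^L_{MN}=B+R/D$, with $B,R\in\mathbb Z[T]$ and $\deg R<\deg D$.

There are infinitely many $K$ conservative for all $x\in\Sigma$. For these, $R(|K|)/D(|K|)$ is an integer, and it tends to $0$ as $|K|\to\infty$. Hence $R$ has infinitely many roots, and $R=0$. ∎

*Proof of Theorem A.* Let $\mathcal C$ be finitary of finite type. If $m+n-l\in\partial\mathbb N^J$, apply Proposition 5.2. Otherwise, Lemma 5.1(c) and Theorem B show that for conservative $K$ there is no conflation $N^K\to L^K\to M^K$, and we take $\varphi^L_{MN}=0$. This proves existence. The case $\mathcal C=\operatorname{mod}A$ is Ringel's conjecture.

Now let $\mathcal C=\operatorname{mod}A$. The valued Auslander–Reiten quiver records $\tau$, the classes $[\theta x]$ for non-projective $x$, and the classes $[\operatorname{rad}x]$ for projective $x$. Extend $\partial$ to an endomorphism of $\mathbb Z^I$ by setting $\partial x=x-[\operatorname{rad}x]$ for projective $x$. For such $x$ we have $P_{\operatorname{rad}x}=\operatorname{rad}(-,x)$. Together with (5.3), this gives
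$$\langle y,\partial x\rangle=\delta_{x,y}\,d_x\qquad(x,y\in I).$$
So $\partial$ is invertible over $\mathbb Q$, and the form $\langle\,,\rangle$ is determined by $\partial$ and the $d_x$. Every ingredient of (5.5) is therefore determined by the labelled quiver. ∎

The same reasoning compares rings that need not contain a field.

**Corollary 5.3.** *Let $A$ and $A'$ be finite rings of finite representation type. Any isomorphism of their valued Auslander–Reiten quivers, as translation quivers, that preserves the numbers $q_x$ preserves all Hall numbers.*

*Proof.* The numbers $|\operatorname{Ext}^1(M,N)_L|$ agree by Theorem B. The preceding argument, with $\log|\operatorname{Hom}|$ and $\log q_x$ in place of $\dim\operatorname{Hom}$ and $d_x$, shows that the numbers $|\operatorname{Hom}(M,N)|$ agree. Apply (5.1) and (5.2). ∎

This extends the classical coincidence of the Hall numbers of $\mathbb Z/p^r$ and $\mathbb F_p[t]/(t^r)$.

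## 6. Generic semi-derived Hall algebras

Let $\mathcal C$ be a finitary exact category of finite type over $k$. As in [Br, Go], its Hall algebra $\mathcal H(\mathcal C)$ has a $\mathbb Q$-basis $u_M$ indexed by isomorphism classes, with product
$$u_Mu_N=\sum_L\frac{|\operatorname{Ext}^1(M,N)_L|}{|\operatorname{Hom}(M,N)|}\,u_L.$$
If $\mathcal C$ is Frobenius, Gorsky's *semi-derived Hall algebra* $\mathcal{SDH}(\mathcal C)$ is the localization of $\mathcal H(\mathcal C)$ at the elements $u_P$ with $P$ projective-injective.

Let $\mathbb T$ be the quantum torus over $\mathbb Z[T^{\pm1}]$ with basis $e^m$, for $m\in\mathbb Z^I$, and product
$$e^me^n=T^{-\langle m,n\rangle}e^{m+n}.$$
At $T=|k|$, with rational coefficients, this is the semi-derived Hall algebra of $\mathcal C$ with its *split* exact structure. For $m\in\mathbb Z^I$ with $m_x\ge0$ for all $x\in J$, put
$$\chi_m=\sum_{0\le s\le v}G_m(v,s)(T)\,e^{m-\partial v}.$$
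This definition is modelled on $q,t$-characters and quantum cluster characters. For hereditary categories, compare [Na, HL, BR].

**Theorem C.**

(a) *The $\chi_m$ are well-defined, linearly independent elements of $\mathbb T$. For $m,n\in\mathbb N^I$,*
$$\chi_m\chi_n=T^{-\langle m,n\rangle}\sum_{v\ge0:\ m+n-\partial v\ge0}\varepsilon^v_{m,n}(T)\,\chi_{m+n-\partial v}.\tag{6.1}$$
*Thus the $\chi_m$ with $m\in\mathbb N^I$ span a subalgebra. For every conservative $K$, its specialization over $\mathbb Q$ at $T=|K|$ is $\mathcal H(\mathcal C^K)$.*

(b) *If $\mathcal C$ is Frobenius, the $\chi_m$ with $m\in\mathbb Z^{I\setminus J}\times\mathbb N^J$ span a subalgebra. For every conservative $K$, its specialization over $\mathbb Q$ at $T=|K|$ is $\mathcal{SDH}(\mathcal C^K)$.*

*Proof.* (a) The polynomial $G_m(v,s)$ depends on $m$ only through the $m_x$ with $x\in J$. So, to check that $\chi_m$ is a finite sum, we may assume $m\ge0$. A quotient of $P_M$ of class $v$ satisfies $d_xv_x\le\langle x,m\rangle$ for all $x\in J$. For any other $v$, Proposition 4.1 shows that $G_m(v,s)(T)$ vanishes at $|K|$ for all conservative $K$, so it is zero. Hence $\chi_m$ and the right side of (6.1) are finite sums.

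The linear form $\sum_{y\in I}\langle y,-\rangle$ is positive on $\partial v$ for $0\neq v\geq 0$, by (5.3). So $\chi_m$ is $e^m$ plus terms of smaller degree for this form. This gives linear independence, also after specialization.

It suffices to prove (6.1) at $T=|K|$ for each conservative $K$. Replacing $\mathcal C$ by $\mathcal C^K$, we may take $T=q=|k|$. By Proposition 4.1,
$$\chi_m=\sum_{U\subseteq P_M\text{ cofinite}}e^{m-\partial[P_M/U]}.$$
Choose a conflation $N\to L_\xi\to M$ for each $\xi\in\operatorname{Ext}^1(M,N)$. By Theorem B, we must show that
$$\sum_\xi\chi_{[L_\xi]}=q^{\langle m,n\rangle}\chi_m\chi_n.\tag{6.2}$$

For $U\subseteq P_{L_\xi}$, let $U_N$ be its preimage in $P_N$ and $U_M$ its image in $P_M$. There is an exact sequence
$$0\to P_N/U_N\to P_{L_\xi}/U\to P_M/U_M\to D_\xi\to0.$$
Since $D_\xi\in\mathcal D$, the subfunctor $U$ is cofinite if and only if $U_M$ and $U_N$ are. In that case put $a=[P_M/U_M]$ and $b=[P_N/U_N]$. By Lemma 3.3, the pair $(\xi,U)$ contributes $e^{m+n-\partial(a+b)}$ to the left side of (6.2).

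Fix cofinite $U_M$ and $U_N$. We count the pairs $(\xi,U)$ that give rise to them. Put $R=P_N/U_N$, with projection $\pi:P_N\to R$. Let $Y\xrightarrow{i}X\to M$, of class $\eta$, be a conflation for $U_M$ as in Lemma 3.2.

The morphism $\xi:P_M\to\mathbb E(-,N)$ must vanish on $U_M$. By (E1), the classes with this property form the group
$$V=\{f_*\eta:f\in\mathcal C(Y,N)\}.$$
By Lemma 3.2(b) and (5.3), $|V|=q^{\langle\partial a,n\rangle}$.

Let $\xi=f_*\eta$, and let $W\subseteq P_{L_\xi}$ be the preimage of $U_M$. The sequence $0\to P_N\to W\to U_M\to0$ is the pushout of $0\to P_Y\to P_X\to U_M\to0$ along $f$. The required subfunctors $U$ correspond to the complements of $R$ in $W/U_N$, and hence to the morphisms $W\to R$ extending $\pi$. By the pushout property and Yoneda's lemma, these correspond to the elements $z\in R(X)$ with
$$R(i)(z)=\pi(f)\quad\text{in }R(Y).$$

The map $\pi:\mathcal C(Y,N)\to R(Y)$ is onto. So the number of pairs $(f,z)$ satisfying this equation is $|R(X)|\,|\mathcal C(Y,N)|/|R(Y)|$. Each $\xi\in V$ arises from $|\mathcal C(Y,N)|/|V|$ maps $f$. Using $[X]-[Y]=m-\partial a$ and (5.3), we find that the number of pairs $(\xi,U)$ is
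$$|V|\,\frac{|R(X)|}{|R(Y)|}=q^{\langle\partial a,n\rangle+\langle m-\partial a,\partial b\rangle}=q^{\langle m,n\rangle-\langle m-\partial a,\,n-\partial b\rangle}.$$
Their total contribution is therefore $q^{\langle m,n\rangle}e^{m-\partial a}e^{n-\partial b}$. Summing over $U_M$ and $U_N$ proves (6.2).

By Theorem B, the structure constants in (6.1) specialize to those of $\mathcal H(\mathcal C^K)$.

(b) The set $I\setminus J$ consists of the indecomposable projective-injectives. It is disjoint from $\tau J$, since no $\tau x$ is injective. For $p\in\mathbb Z^{I\setminus J}$, formula (5.3) therefore gives $\langle p,\partial v\rangle=\langle\partial v,p\rangle=0$. Also $G_{m+p}=G_m$. Hence
$$\chi_p=e^p,\qquad\chi_p\chi_m=T^{-\langle p,m\rangle}\chi_{m+p},\qquad\chi_m\chi_p=T^{-\langle m,p\rangle}\chi_{m+p}.$$
So the span in (b) is the subalgebra generated by the algebra of (a) and the inverses of the $\chi_p$ with $p\ge0$. Each of its elements has the form $\chi_p^{-1}h$, with $p\geq0$ and $h$ in the algebra of (a). It is therefore the Ore localization of that algebra at these $\chi_p$. The same argument applies after specialization, where this localization is $\mathcal{SDH}(\mathcal C^K)$ by definition. ∎
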